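\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\fP}{\mathfrak P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
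\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title[A Kadison--Singer theorem for polynomials]{A Kadison--Singer theorem for noncommutative polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 46L54, 46L05, 60B20}
\keywords{frame, selector, Kadison--Singer problem, strong convergence, free independence}

\begin{abstract}
Let $T_1,\dots,T_s$ be contractions on $\ell^2(I)$ whose short words have small off-diagonal entries. We show that $I$ can be partitioned so that the coordinate projections behave, in operator norm, as if they were freely independent of the $T_j$ over the diagonal. Every noncommutative polynomial of bounded degree has norm at most $\epsilon$ above its free value, and every gap in its free spectrum survives. The smallness required does not depend on the dimension, which may be infinite. A random partition does not achieve this.

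As a consequence, every unit norm tight frame of sufficiently small coherence has a partition whose partial frame operators have, jointly, the spectra predicted by free probability. We give applications to frame multipliers, to Gabor and exponential systems, and to the spectral radius of signed matrices.
\end{abstract}
\maketitle

\section{Introduction}

A sequence $\{f_i\}_{i\in I}$ in a Hilbert space is a \emph{frame} if its frame operator $\sum_i f_i\otimes f_i$ is bounded and invertible. It is \emph{tight} if this operator is a multiple of the identity. The discretization problem of Ali, Antoine and Gazeau \cite{AAG} asks when a frame can be extracted from a continuous one. Freeman and Speegle \cite{FS} showed that boundedness suffices, and Bownik \cite{Bo} that tightness can be nearly preserved. Bownik and Yu \cite{BY} obtained nearly tight samples that are also uniformly discrete. Samples of nearly critical density were constructed by Bownik and van Velthoven \cite{BV1,BV2}.

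These results rest on the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava \cite{MSS}. It is used as a \emph{selector theorem}: one can choose $J\subseteq I$ so that $\sum_{i\in J}f_i\otimes f_i$ is near its average over random choices. This determines the sampled operator only when the sample is very redundant, and it concerns a quantity that is linear in the choice. It leaves three questions about what a selector can achieve.
\begin{enumerate}[(i)]\setlength\itemsep{0.3em}
\item Spectrum: At bounded redundancy, can one prescribe the whole spectrum of the sampled operator, including its gaps?
\item Nonlinearity: Can one control products, commutators and other polynomials in several sampled operators?
\item Dimension: Can this be done with no dependence on the dimension?
\end{enumerate}

Free probability predicts the answer to (i) and (ii). For eigenvalue distributions of random subframes and related models see \cite{HZG,Ku,AF,ACDGM}. For norms there is the theory of strong convergence \cite{HT,CM,BBH}, derandomized in \cite{WLZ}. Its estimates concern specific ensembles of growing size, or require parameters smaller than a negative power of the logarithm of the dimension. The same restriction appears in the paving theorem of Bourgain and Tzafriri \cite{BT}, and removing it there amounts to solving the Kadison--Singer problem. The dimension-free theorems known to us \cite{MSS,RS,EJ,Ka,SY,Ba} bound linear expressions or the ends of the spectrum of a compression. We answer all three questions affirmatively for incoherent operators.

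Let $I$ be countable and $H_I=\ell^2(I;\C^r)$. Write $E(A)$ for the block diagonal part of an operator $A$ on $H_I$. For a tuple $T=(T_1,\dots,T_s)$ of contractions put
\[
\cW_0=\{1,T_j,T_j^*:j\le s\},\qquad \cW_{m+1}=\{AB,\ E(A):A,B\in\cW_m\}.
\]
We call $T$ \emph{$(m,\delta)$-incoherent} if all entries of $A-E(A)$ have modulus at most $\delta$, for every $A\in\cW_m$.

Let $(\Omega,\mu)$ be a finite probability space with full support. A partition $\{I_\omega\}_{\omega\in\Omega}$ of $I$ gives coordinate projections $Q=(Q_\omega)$. To describe the ideal behavior of $Q$, take for each $i\in I$ a partition of unity $(q^{(i)}_\omega)$ with traces $\mu(\omega)$, freely independent for distinct $i$. Set
\[
\widehat Q_\omega=\sum_{i\in I}e_{ii}\otimes q_\omega^{(i)},
\]
and identify $T_j$ with $T_j\otimes1$. With classical independence in place of freeness, $\widehat Q$ would be the random partition. Let $\mathcal P_L$ denote the noncommutative $*$-polynomials of degree at most $L$ with coefficients of modulus at most $L$.

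\begin{theorem}\label{main}
Given $r,s,L\in\N$, $(\Omega,\mu)$ and $\epsilon>0$, there are $m\in\N$ and $\delta>0$ with the following property. For every countable $I$ and every $(m,\delta)$-incoherent $s$-tuple $T$ of contractions on $H_I$, there is a partition of $I$ such that
\begin{equation}\label{mainineq}
\|p(T,Q)\|\le\|p(T,\widehat Q)\|+\epsilon\qquad\text{for all }p\in\mathcal P_L,
\end{equation}
and, for all self-adjoint $p\in\mathcal P_L$,
\begin{equation}\label{mainspec}
\spec p(T,Q)\subseteq\spec p(T,\widehat Q)+(-\epsilon,\epsilon).
\end{equation}
\end{theorem}

The fibers $\C^r$ accommodate matrix coefficients and direct sums. They also accommodate selectors that take one vector from each cell of size $r$: let $\Omega=\{1,\dots,r\}$, include the matrix units $e_{\omega\omega}$ in $T$, and use $\sum_\omega e_{\omega\omega}Q_\omega$.

For a tight frame the hypothesis is ordinary coherence, and the conclusion becomes an approximate equality. Let $P$ be a projection of trace $1/R$, free from a partition of unity $(q_\omega)$ with traces $\mu(\omega)$. Let $Y_\omega=R\,Pq_\omega P$, acting on the range of $P$.

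\begin{theorem}\label{frames}
Given $R>1$, $L\in\N$, $(\Omega,\mu)$ and $\epsilon>0$, there is $\delta>0$ with the following property. Let $\{f_i\}_{i\in I}$ be a finite or infinite unit norm tight frame with frame bound $R$ and $|\ip{f_i}{f_j}|\le\delta$ for $i\ne j$. Then $I$ has a partition such that the operators $S_\omega=\sum_{i\in I_\omega}f_i\otimes f_i$ satisfy
\[
\bigl|\,\|p(S)\|-\|p(Y)\|\,\bigr|<\epsilon\qquad\text{for all }p\in\mathcal P_L .
\]
For self-adjoint $p\in\mathcal P_L$, the spectra of $p(S)$ and $p(Y)$ are at Hausdorff distance less than $\epsilon$.
\end{theorem}

Incoherence cannot be dropped from Theorem \ref{main}; see Remark \ref{needed}. So the theorem complements \cite{BY} and does not apply to frames with strong local correlations, such as Gaussian Gabor frames. The constants $m,\delta$ come from compactness and are not effective.

Popa \cite{Po} derived paving from free independence for ultraproducts of singular maximal abelian subalgebras of $\mathrm{II}_1$ factors. There the trace is faithful, so moments determine norms. In a norm ultraproduct they do not. This is the difficulty here, as it is in the theory of selfless $C^*$-algebras \cite{Ro,HKPR,Oz}. Our proof selects the partition on $N$ sparse cells, one after another. Each selection may create eigenvalues that no moment detects. We arrange that all later selections act on the corresponding vectors exactly as free variables would. Every outlier is then due to a single cell, and the final error is the \emph{maximum} of $N$ small errors instead of their sum.

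Section \ref{prelim} contains the free model and the linear tools. Theorem \ref{main} is proved in Section \ref{proof}. Theorem \ref{frames} and further applications are in Section \ref{apps}.

\section{Preliminaries}\label{prelim}

The integer $r$ is fixed throughout. ``Diagonal'' means block diagonal with respect to $I$. A \emph{coordinate projection} is the projection onto $\ell^2(J;\C^r)$ for some $J\subseteq I$; it commutes with all diagonal operators. A function is \emph{centered} if it has mean zero. Square brackets denote closed linear spans.

\subsection{The free model}
Let $(\Sigma,\nu)$ be a finite probability space with full support. Let $\mathsf F$ be the Hilbert space free product of copies $L^2(\Sigma)^{(i)}$, $i\in I$, of $L^2(\Sigma,\nu)$; see \cite{VDN}. It is the orthogonal sum of the vacuum line $\C1$ and the tensor products of the centered subspaces along strings $i_1\neq i_2\ne\dots\ne i_l$. A function $f\in C(\Sigma)$ acts through the $i$-th copy as an operator $f^{(i)}$. The vacuum state $\tau$ is a faithful trace on the von Neumann algebra generated by these operators.

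Let $\Pi_i$ be the projection onto the strings with $i_1=i$. On $H_I\otimes\mathsf F$ put
\[
\widehat f=\sum_ie_{ii}\otimes f^{(i)},\qquad \Pi=\sum_ie_{ii}\otimes\Pi_i .
\]
The $\Pi_i$ are mutually orthogonal, and $\Pi_i^\perp f^{(i)}\Pi_i^\perp=\nu(f)\Pi_i^\perp$. Hence
\begin{equation}\label{pingpong}
\Pi k\Pi=0\quad\text{if }E(k)=0,\qquad\qquad \Pi^\perp\widehat f\,\Pi^\perp=\nu(f)\Pi^\perp .
\end{equation}
The subspace $\mathcal E_i=e_i\otimes\C^r\otimes L^2(\Sigma)^{(i)}$ is invariant under diagonal operators and under every $\widehat f$, which acts on it by multiplication.

\begin{lemma}\label{core}
Let $w=k_0\widehat f_1k_1\cdots\widehat f_lk_l$, where $l\ge0$, the $f_j$ are centered and $E(k_j)=0$. Then:
\begin{enumerate}[(a)]
\item $\|\widehat hw\widehat h\|\le2\nu(h)^{1/2}\|w\|$ for every indicator function $h$ on $\Sigma$;
\item the compression of $w$ to each $\mathcal E_i$ is zero.
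\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{pingpong}, each $k_j$ maps $\ran\Pi$ into $\ran\Pi^\perp$, and each $\widehat f_j$ maps $\ran\Pi^\perp$ into $\ran\Pi$. So $\Pi w\Pi=0$. Since $\|\widehat h\Pi^\perp\|^2=\nu(h)$, this gives (a). Part (b) is clear for $l=0$. For $l\ge1$, both $k_l$ and $k_0^*$ map $\mathcal E_i$ into $\ran\Pi^\perp$. Thus $\widehat f_1k_1\cdots\widehat f_lk_l\mathcal E_i\subseteq\ran\Pi$ is orthogonal to $k_0^*\mathcal E_i$.
\end{proof}

\subsection{Paving and discrepancy}
We use the paving theorem in the following form. It follows from the scalar case \cite[Theorem 6.1]{MSS} by treating the real and imaginary parts of the $r^2$ components of each operator and taking a common refinement.

\begin{theorem}\label{paving}
For $\theta>0$ and $n\in\N$ there is $M=M(\theta,n,r)$ such that, for any $n$ contractions $k$ on $H_I$ with $E(k)=0$, there are coordinate projections with $P_1+\dots+P_M=1$ and $\|\sum_tP_tkP_t\|\le\theta$ for each $k$.
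\end{theorem}

We also need a discrepancy bound in terms of the Schatten norm $\|A\|_4$. The method is not ours. It is the budget argument of \cite{EJ,Ka}, with the Schatten norm costs of \cite{SY}, in the form given in \cite{Ba}. The theorem in \cite{Ba} assumes bounded rank, so we include a proof.

\begin{proposition}\label{disc}
Let $A_j$ be countably many positive operators on a separable Hilbert space, with $\sum_jA_j\le1$ and $\|A_j\|_4\le\delta$. Then $\|\sum_j\varepsilon_jA_j\|\le20\sqrt\delta$ for some signs $\varepsilon_j$.
\end{proposition}
\begin{proof}
By compressing and taking a pointwise limit of signs, we may assume that we have finitely many nonzero matrices. Put $u=20\sqrt\delta$, $K=64$, $\psi(x)=\sqrt{1-x^2}$, $B_j=A_j\oplus A_j$ and $U=1\oplus(-1)$. For vectors $x,b$ with $|x_j|\le1$ let
\[
Z=u-\sum_j(b_j+x_jU)B_j .
\]
When $Z>0$, let
\[
M_j=Z^{-1/2}B_jZ^{-1/2},\qquad c_j=\|M_j\|_4,\qquad \sigma_j=b_j-K\psi(x_j)c_j .
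\]
Call $j$ \emph{active} if $|x_j|<1$. Call $(x,b)$ a \emph{state} if $Z>0$, $\sigma_j>0$ for active $j$, and $b_j=0$ for the other $j$. The pair $x=0$, $b_j=u/2$ is a state, since then $Z\ge u/2$ and $c_j\le3\delta/u$. A state with no active index gives the required signs.

Suppose that the least possible number $n$ of active indices is positive. Fix a state attaining it, and consider all states with the same active set and the same inactive coordinates. From now on indices are active. In each such state $b_j<1-|x_j|$. Otherwise we could round $x_j$ to a nearest sign and put $b_j=0$, which does not decrease $Z$ or any other $\sigma_i$. Since $1-|x|\le\psi(x)^2$, we get
\begin{equation}\label{light}
Kc_j<\psi(x_j)\le1 .
\end{equation}
In particular $B_j\le Z$, so any two of these states satisfy $Z'\le(1+2n)Z$. It follows that $\Phi=\sum_j1/\sigma_j$ has compact sublevel sets. Consider a minimizer and put $\lambda_j=\sigma_j^{-2}$.

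Move $(x,b)$ along a line with velocity $(\xi,\beta)\in\mathbb R^{2n}$, and let $X=\sum_j(\beta_j+\xi_jU)M_j$. Then $c_j(t)^4=\tr\bigl(M_j(1-tX)^{-1}\bigr)^4$. The coefficient of $t^2$ is a sum of ten terms $\tr(M_j^iXM_j^{4-i}X)$. Each is at most $\tr(M_j^4X^2)$, by the arithmetic--geometric mean inequality in an eigenbasis of $M_j$. Hence
\begin{equation}\label{deriv}
\dot c_j=c_j^{-3}\tr(M_j^4X),\qquad \ddot c_j+3\dot c_j^2/c_j\le5c_j^{-3}\tr(M_j^4X^2).
\end{equation}
Let $W=K\sum_j\lambda_j\psi(x_j)c_j^{-3}M_j^4$. Stationarity of $\Phi$ in $b_j$ says that $\tr(WM_j)=\lambda_j$. So the positive quadratic form $\tr(WX^2)$ in $(\xi,\beta)$ has diagonal entries $\tr(WM_j^2)\le\lambda_jc_j$. Its trace relative to the form $G=\sum_j\lambda_jc_j(\xi_j^2+\beta_j^2)$ is at most $2n$. Therefore $\tr(WX^2)\le2G$ on a subspace of dimension greater than $n$. Choose a nonzero velocity in this subspace with $\dot\sigma_j=0$ for all $j$.

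Omit the index $j$. We have $-\psi''=\psi^{-3}$ and $|\psi'|\le\psi^{-1}$. The equation $\beta=K\psi'c\xi+K\psi\dot c$ and \eqref{light} give $c\beta^2\le2c\xi^2+2\psi\dot c^2/c$. Therefore
\[
-\psi''c\xi^2-2\psi'\xi\dot c+\frac{3\psi\dot c^2}{c}\ \ge\ \frac{c\xi^2}{2\psi^3}+\frac{\psi\dot c^2}c\ \ge\ \frac{c(\xi^2+\beta^2)}6 .
\]
Together with \eqref{deriv} this yields $-\ddot\Phi=\sum_j\lambda_j\ddot\sigma_j\ge(K/6-10)G>0$, which contradicts minimality.
\end{proof}

\subsection{Ultraproducts}
Fix countable sets $I_n$ and a free ultrafilter $\cU$ on $\N$. Let $\cM$ be the norm ultraproduct of the algebras $B(H_{I_n})$. Let $\cD\subseteq\cM$ be the ultraproduct of the diagonal subalgebras, with expectation $E:\cM\to\cD$. Coordinate projections and partitions in $\cM$ are those represented by sequences of such objects. Define
\[
\cS=\Bigl\{k\in\cM:\lim_{\cU}\sup_{\alpha,\beta}|k_n(\alpha,\beta)|=0\Bigr\},\qquad \cR=\{y\in\cM:E(yy^*)=0\}.
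\]
Thus $\cS$ consists of the elements with small entries, and $\cR$ of those with small rows. The space $\cS$ is a closed self-adjoint $\cD$-bimodule, and its elements have representatives with zero diagonal. By positivity,
\begin{equation}\label{rows}
y\in\cR\iff yy^*\in\cS .
\end{equation}

We use the usual diagonal principle \cite[Lemma 3.1]{KR}. Consider countably many conditions $\lim_\cU\varphi_n(x_n)=0$, with $\varphi_n\geq0$, on a sequence $(x_n)$. If any finitely many of them can be met to any accuracy, then all of them can be met exactly.

\section{Main Result}\label{proof}

We first construct partitions that are free in an algebraic sense and act freely on $\cR$. This step uses no incoherence. We then apply it on $N$ cells in succession and locate the outliers.

\subsection{Good partitions}
Let $Q=(Q_\omega)$ be a partition of a coordinate projection $P\in\cM$, and write $f(Q)=\sum_\omega f(\omega)Q_\omega$.

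\begin{definition}
Let $\cB\subseteq\cM$ be a separable $C^*$-subalgebra and let $m,m'\in\N\cup\{\infty\}$. Consider words
\[
w=f_1(Q)k_1f_2(Q)\cdots k_{l-1}f_l(Q),\qquad l\ge1,\quad\mu(f_j)=0,\quad k_j\in\cB\cap\cS,
\]
and the conditions
\begin{enumerate}
\item[(G1)] $kwk'\in\cS$ for all $k,k'\in\cB\cap\cS$;
\item[(G2)] $x^*wy=0$ for all $x,y\in\cB\cap\cR$.
\end{enumerate}
We say that $Q$ is \emph{$(m,m')$-good for $\cB$}, with law $\mu$, if (G1) holds whenever $l\le m$ and (G2) holds whenever $l\le m'$. It is \emph{good} if it is $(\infty,\infty)$-good.
\end{definition}

\begin{lemma}\label{linear}
For all $\cB$, $P$ and $\mu$ there is a $(1,1)$-good partition of $P$.
\end{lemma}
\begin{proof}
By separability and the diagonal principle, it suffices to treat finitely many pairs of contractions $k,k'\in\cS$ and $x,y\in\cR$. Take contractive representatives. Let $\delta_n\to0$ along $\cU$ bound the entries of the $k_n,k_n'$ and the norms of the rows of the $x_n,y_n$. We suppress $n$. For a bounded real function $\theta$ on $I$, let $\|\theta\|_*$ be the supremum of the numbers $|(k\theta k')(\alpha,\beta)|$ and $\|x^*\theta y\|$ over all our pairs and all $\alpha,\beta$.

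For $\gamma\in I\times\{1,\dots,r\}$, let $A_\gamma$ be the direct sum, over our pairs, of the following positive operators:
\begin{itemize}
\item the four diagonal operators, indexed by $(\alpha,\beta)$, whose entries are the positive and negative parts of the real and imaginary parts of $k(\alpha,\gamma)k'(\gamma,\beta)$;
\item the four rank one operators $z^*e_{\gamma\gamma}z$, where $z=(x+i^ty)/2$ and $t=0,1,2,3$.
\end{itemize}
The Cauchy--Schwarz inequality gives $\sum_\gamma A_\gamma\le1$. Also $\|A_\gamma\|_4=O(\delta)$, because
\[
\sum_{\alpha,\beta}|k(\alpha,\gamma)k'(\gamma,\beta)|^4\le\delta^4 .
\]
Sum the $A_\gamma$ over each fiber and apply Proposition \ref{disc}. By polarization, every $J\subseteq I$ carries signs $\varepsilon$ with $\|\varepsilon1_J\|_*\le\kappa$, where $\kappa=O(\sqrt\delta)$.

We now round as in \cite{LSV}. Let $\theta$ be a function with values in $[0,1]\cap2^{-t}\Z$. Add $2^{-t}\varepsilon$ on the set where its $t$-th binary digit is $1$, and repeat with $t-1,\dots,1$. This gives an indicator function, supported in the support of $\theta$, within $\kappa$ of $\theta$ in $\|\cdot\|_*$. Hence for every $J$ and $c\in[0,1]$ there is $J'\subseteq J$ with $\|1_{J'}-c1_J\|_*\le\kappa+\delta$. Splitting off the parts one at a time, we get a partition with $\|Q_\omega-\mu(\omega)P\|_*\to0$ along $\cU$. Finally, $f(Q)=\sum_\omega f(\omega)(Q_\omega-\mu(\omega)P)$ for centered $f$.
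\end{proof}

\begin{lemma}\label{glue}
Let $\cB_0\subseteq\dots\subseteq\cB_M$ be separable. For $1\le t\le M$ let $Q^t\subseteq\cB_t$ be a partition of some coordinate projection, with some law, that is $(m,m')$-good for $\cB_{t-1}$. Let
\[
w=f_1(Q^{t_1})k_1\cdots k_{l-1}f_l(Q^{t_l}),
\]
where the $f_j$ are centered and $k_j\in\cB_0\cap\cS$.
\begin{enumerate}[(a)]
\item If no index $t$ occurs more than $m$ times, then $w$ satisfies (G1) for $\cB_0$.
\item If $m=\infty$ and no index occurs more than $m'$ times, then $w$ satisfies (G2) for $\cB_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the largest index $t$ that occurs. Cut $kwk'$ at the letters of index $t$. Each remaining piece is either an element of $\cB_0\cap\cS$, or a product of the form in (G1) with smaller indices. So all pieces lie in $\cB_{t-1}\cap\cS$, and (G1) for $Q^t$ gives (a).

Cut $x^*wy$ in the same way. The inner pieces lie in $\cB_{t-1}\cap\cS$. The last piece is either $y$, or $z=kw'y$ with $k\in\cB_0\cap\cS$ and $w'$ a word with smaller indices. In the latter case
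\[
zz^*=kw'(yy^*)w'^*k^*\in\cS
\]
by (a) and \eqref{rows}, so $z\in\cB_{t-1}\cap\cR$. The same holds for the adjoint of the first piece. Now (G2) for $Q^t$ gives (b).
\end{proof}

\begin{proposition}\label{good}
For all $\cB$, $P$ and $\mu$ there is a good partition of $P$.
\end{proposition}
\begin{proof}
We prove existence, for all $\cB$ and $P$, first with parameters $(j,1)$ and then with parameters $(\infty,j)$, by induction on $j$. The first induction starts from Lemma \ref{linear}. The diagonal principle passes from all $(j,1)$ to $(\infty,1)$, and from all $(\infty,j)$ to $(\infty,\infty)$. The two inductive steps are the same.

Let $j\ge2$. Fix $\theta>0$ and finitely many of the required conditions. By Theorem \ref{paving} there is a partition $1=P_1+\dots+P_M$ with $\|\sum_tP_tkP_t\|\le\theta$ for all inner factors $k$ of the words involved. Let $\cB_0=C^*(\cB,P,P_1,\dots,P_M)$. Choose successively a partition $Q^t$ of $PP_t$ that is good for $\cB_{t-1}$ with $j$ replaced by $j-1$, and let $\cB_t=C^*(\cB_{t-1},Q^t)$. Put $Q=\sum_tQ^t$.

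The conditions governed by the unchanged parameter hold exactly. In the first induction this is (G2) for $l=1$, which is linear in $Q$. In the second it is (G1) for all $l$, which follows from Lemma \ref{glue}(a) on expanding each letter.

Each remaining condition involves a word of length $l\le j$. Replace each inner factor $k$ by $\sum_{t\ne t'}P_tkP_{t'}$. This changes the word by $O(\theta)$ in norm, with a constant independent of $M$. The new word is a finite sum of words as in Lemma \ref{glue} in which consecutive indices differ. In each of them an index occurs at most $\lceil j/2\rceil\le j-1$ times. So the condition holds up to $O(\theta)$, and the diagonal principle completes the step.
\end{proof}

\subsection{Selection on $N$ cells}
For the rest of this section, $\cA\subseteq\cM$ is a separable unital $C^*$-subalgebra such that
\begin{equation}\label{incoh}
D:=E(\cA)\subseteq\cA,\qquad u-E(u)\in\cS\quad\text{for all }u\in\cA .
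\end{equation}
Fix $N\in\N$. By Proposition \ref{good}, choose a partition $1=P_1+\dots+P_N$ into \emph{cells} that is good for $\cA$ with the uniform law. Let $\cB_0=C^*(\cA,P_1,\dots,P_N)$. For $a=1,\dots,N$, choose a partition $Q^a$ of $P_a$ that is good for $\cB_{a-1}$ with law $\mu$, and let $\cB_a=C^*(\cB_{a-1},Q^a)$. Our partition will be $Q_\omega=\sum_aQ^a_\omega$.

Let $\Sigma=\{1,\dots,N\}\times\Omega$, with $\nu$ the product of the uniform measure and $\mu$. Let $\fP$ be the universal unital $*$-algebra generated by $\cA$ and $C(\Sigma)$ in which $D$ commutes with $C(\Sigma)$. It has two natural homomorphisms.
\begin{itemize}
\item The \emph{actual} one, $\pi:\fP\to\cB_N$, is the identity on $\cA$ and sends $1_{(a,\omega)}$ to $Q^a_\omega$.
\item The \emph{free} one, $\rho$, takes values in the ultraproduct of the algebras $B(H_{I_n}\otimes\mathsf F_n)$. It sends $u\in\cA$ to $u\otimes1$ and $f\in C(\Sigma)$ to $\widehat f$.
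\end{itemize}
We write $|z|=\|\rho(z)\|$.

For $F\subseteq\{1,\dots,N\}$, let $C_F\subseteq C(\Sigma)$ consist of the functions that do not depend on $\omega$ when $a\notin F$. Let $\fP_F$ be generated by $\cA$ and $C_F$. Then $\pi(\fP_{\{1,\dots,a\}})$ is dense in $\cB_a$. Put $\fP^a=\fP_{\{1,\dots,N\}\setminus\{a\}}$; in particular $\fP^0=\fP$.

Let $\fP^\flat$ be generated by $\cA$ and $C(\Omega)\subseteq C(\Sigma)$. Since $\tau$ is faithful, the copies of $C(\Omega)$ generate the same von Neumann algebra, up to isomorphism, in the free products built from $\Sigma$ and from $\Omega$. So for $p\in\fP^\flat$ the number $|p|$ is the norm in the free model over $\Omega$, and does not depend on $N$. Our aim is to show that $\limsup_N\|\pi(p)\|\le|p|$.

A \emph{core word} is a product $k_0f_1k_1\cdots f_lk_l$ with $l\ge0$, $k_j\in\cA\cap\cS$ and centered $f_j\in C(\Sigma)$.

\begin{lemma}\label{normal}
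Every $z\in\fP_F$ is the sum of an element $z_0\in D\otimes C_F$ and finitely many terms $cwc'$, where $c,c'\in C_F$ and $w$ is a core word with $f_j\in C_F$. The same holds for $\fP^\flat$ and $C(\Omega)$. Moreover:
\begin{enumerate}[(a)]
\item $z\mapsto z_0$ is a well defined $D\otimes C(\Sigma)$-bimodule map, and $\rho(z)\ge0$ implies $z_0\ge0$;
\item $\pi(z)-\pi(z_0)\in\cS$. Hence $E(\pi(z))=\pi(z_0)$, and every $\cB_a$ satisfies \eqref{incoh}.
\end{enumerate}
\end{lemma}
\begin{proof}
The span of such elements contains $1$ and is stable under left multiplication by $C_F$ and by $D$. To multiply $cwc'$ by $k\in\cA\cap\cS$, split $c$ into a centered function and a constant. In the constant term, split $kk_0$ into an element of $\cA\cap\cS$ and an element of $D$, which can be moved to the right. This proves the decomposition.

By Lemma \ref{core}(b), $z_0$ is obtained by compressing $\rho(z)$ to the subspaces $\mathcal E_i$. This gives (a). A centered function on $\Sigma$ is the sum of a centered function of $a$ and of centered functions of $\omega$ supported on single cells. So Lemma \ref{glue}(a), applied to the chain $\cA\subseteq\cB_0\subseteq\dots\subseteq\cB_N$, shows that $\pi(w)\in\cS$ for every core word $w$. This gives (b).
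\end{proof}

We shall use the following observation repeatedly. Let $\pi'$ be a representation of a $*$-algebra with a cyclic subspace $\cK$. Suppose that
\begin{equation}\label{test}
\ip{\pi'(z)\eta}{\eta}\ge0\quad\text{for all }\eta\in\cK\text{ and all }z=v^*(\lambda^2-p^*p)v,
\end{equation}
where $v$ ranges over the algebra. Then $\|\pi'(p)\|\le\lambda$. Indeed, the spectral projection of $\pi'(p^*p)$ for $(\lambda^2,\infty)$ vanishes on the cyclic subspace generated by each $\eta$.

The next proposition is the heart of the proof. It says that each part of the spectrum feels the failure of freeness on at most one cell. Step 3 adapts the decomposition of induced representations used in \cite{BD}.

\begin{proposition}\label{birth}
Let $\cB_N$ act faithfully and unitally on a Hilbert space $\cH$. Then $\cH=\cH_0\oplus\dots\oplus\cH_N$, where the $\cH_a$ are reducing subspaces and
\begin{enumerate}[(a)]
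\item $\|\pi(p)|_{\cH_0}\|\le|p|$ for $p\in\fP^\flat$;
\item $\|\pi(p)|_{\cH_a}\|\le|p|$ for $p\in\fP^a$ and $1\le a\le N$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $0\le a<N$ let
\[
\cJ_a=\{x\in\cB_a:E(b^*x^*xb)=0\text{ for all }b\in\cB_a\},
\]
and let $\cJ_N=\cB_N$. Each $\cJ_a$ is a closed two-sided ideal of $\cB_a$. It is therefore self-adjoint, and $\cJ_a\subseteq\cR$ for $a<N$. Define $\cH_a$ by
\[
\cH_0\oplus\dots\oplus\cH_a=[\cB_N\cJ_{a'}\cH:a'\le a].
\]
These subspaces are reducing. The subspace $\cK=[\cJ_a\cH_a]$ is $\cB_a$-invariant and is cyclic for $\cB_N$ in $\cH_a$. If $a\ge1$, then $\cJ_{a-1}\cH_a=0$. We fix $a$ from now on.

\smallskip
\emph{Step 1: late words.}
A \emph{late letter} is a centered function of $\omega$ supported on one cell $a'>a$, or its image under $\pi$. A \emph{late word} of length $l\ge1$ is a product $f_1k_1\cdots k_{l-1}f_l$ of late letters and elements $k_j\in\cB_a\cap\cS$. Apply Lemma \ref{glue}(b) to the chain $\cB_a\subseteq\dots\subseteq\cB_N$. It gives
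\begin{equation}\label{kill}
\ip{bwb'\eta}{\eta'}=0\qquad\text{for late words }w,\quad b,b'\in\cB_a,\quad\eta,\eta'\in\cK .
\end{equation}

A product of two late letters is a late letter plus a multiple of a cell projection. Let $\mathfrak E=\fP_{\{1,\dots,a-1\}}$, which is $\fP_\emptyset$ for $a\leq1$. Then $\fP^a$ is generated by $\mathfrak E$ and the late letters. Split each element of $\mathfrak E$ standing between two late letters as $b_0+(b-b_0)$, and note that $b_0$ commutes with late letters. By induction on the number of late letters, every $z\in\fP^a$ has the form
\begin{equation}\label{early}
z=z'+\sum b\,f_1k_1\cdots k_{l-1}f_l\,b',\qquad z',b,b',k_j\in\mathfrak E,\quad(k_j)_0=0,
\end{equation}
with late letters $f_j$ and $l\geq1$. If $z$ is self-adjoint, we may take $z'$ self-adjoint. By Lemma \ref{normal}(b), $\pi$ maps each $f_1k_1\cdots f_l$ to a late word. In the same way, $\cB_N$ is the closed span of $\cB_a$ and the products $bwb'$, with $w$ a late word and $b,b'\in\cB_a$.

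\smallskip
\emph{Step 2: proof of (a).}
Let $a=0$. Define a representation $\rho'$ of $\fP$ in the free model over $\Omega$ by keeping the actual cells:
\[
\rho'(u)=u\otimes1\quad(u\in\cA),\qquad \rho'(1_{(a',\omega)})=P_{a'}\widehat Q_\omega .
\]
Let $p\in\fP^\flat$, $v\in\fP$ and $z=v^*(|p|^2-p^*p)v$. Since $\|\rho'(p)\|=|p|$, we have $\rho'(z)\ge0$. By \eqref{pingpong}, the image of $f_1k_1\cdots f_l$ maps $\ran\Pi^\perp$ into $\ran\Pi$. So every term of the sum in \eqref{early} has zero compression to $H_I\otimes\C1$, and the compression of $\rho'(z)$ is $\pi(z')$. Hence $\pi(z')\ge0$. By \eqref{kill},
\[
\ip{\pi(z)\eta}\eta=\ip{\pi(z')\eta}\eta\ge0\qquad\text{for }\eta\in\cK .
\]
Now \eqref{test} gives (a).

\smallskip
\emph{Step 3: a cyclic subspace for $\fP^a$.}
Let $a\ge1$. Let $\cV_l$ be the closed span of the vectors $w\eta$, with $w$ a late word of length $l$ and $\eta\in\cK$. Put
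\[
\cV=[\cV_l:l\ge1],\qquad \cN_0=\cK,\qquad \cN_l=[\cB_a\cV_l].
\]
By Step 1 the spaces $\cN_l$ span $\cH_a$.

We claim that they are mutually orthogonal. Consider $\ip{bw\eta}{w'\eta'}$, where $b\in\cB_a$ and the lengths satisfy $l>l'\ge0$. For $l'=0$ it vanishes by \eqref{kill}. For $l'\ge1$, the part $b-E(b)$ contributes zero by \eqref{kill}. The part $E(b)$ commutes with the first letters of $w$ and $w'$. The product of these two letters is a late letter, which again contributes zero, plus a multiple of a cell projection. What remains is an inner product of the same kind with lengths $l-1$ and $l'-1$. The claim follows by induction.

The space $\cV$ is invariant under $E(\cB_a)$. By \eqref{kill}, $k\cV\perp\cV$ for $k\in\cB_a\cap\cS$. Thus
\[
\cH_a=\cK\oplus\cV\oplus[(\cB_a\cap\cS)\cV].
\]
Late letters map the first and third summands into $\cV$. It follows that every late word maps $\cH_a\ominus\cV$ into $\cV$. Put $\cK'=\cH_a\ominus[\cB_{a-1}\cV]$. This subspace is $\cB_{a-1}$-invariant and orthogonal to $\cV$. So \eqref{early} gives
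\begin{equation}\label{compress}
\ip{\pi(z)\eta}\eta=\ip{\pi(z')\eta}\eta\qquad\text{for }z\in\fP^a,\quad\eta\in\cK'.
\end{equation}
By orthogonality of the $\cN_l$, we have $\cN_0\subseteq\cK'$ and
\[
\cN_l=(\cN_l\cap\cK')\oplus[\cB_{a-1}\cV_l]\qquad(l\ge1).
\]
Also $\cV_l$ lies in the closed span of the images of $\cN_{l-1}$ under late letters. By induction on $l$, the subspace $\cK'$ is cyclic for $\fP^a$ in $\cH_a$.

\smallskip
\emph{Step 4: proof of (b).}
Let $\mathbb E$ be the positive map on $D\otimes C(\Sigma)$ that averages over $\omega$ in each cell $a'>a$. We claim that $\mathbb E(z_0)=(z')_0$ in \eqref{early}. To see this, expand $b$, $b'$ and the $k_j$ by Lemma \ref{normal}. If $f$ is a late letter and $c,c'\in C_{\{1,\dots,a-1\}}$, then $cfc'$ is centered and $\mathbb E(cfc')=0$. So each resulting term either has the form $cwc'$ with $w$ a core word, or lies in $D\otimes C(\Sigma)$ and is annihilated by $\mathbb E$. This proves the claim.

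Let $z\in\fP^a$ be self-adjoint with $\rho(z)\ge0$, and put $y=\pi(z')\in\cB_{a-1}$. For $b\in\mathfrak E$, the claim and Lemma \ref{normal} give
\[
E\bigl(\pi(b)^*y\,\pi(b)\bigr)=\pi\bigl(\mathbb E((b^*zb)_0)\bigr)\ge0 .
\]
By density, $E(b^*yb)\ge0$ for all $b\in\cB_{a-1}$. Let $y_-$ be the negative part of $y$. Replacing $b$ by $y_-b$ gives $E(b^*y_-^3b)=0$ for all $b$. So $y_-\in\cJ_{a-1}$, and $y\ge0$ on $\cH_a$. Now \eqref{compress} and \eqref{test} give (b).
\end{proof}

It remains to show that an arbitrary choice on one sparse cell does little harm.

\begin{lemma}\label{onecell}
For each $N$ let $\pi_N$ be a unital representation of the corresponding algebra $\fP$. Suppose there is $a=a_N\in\{1,\dots,N\}$ with $\|\pi_N(z)\|\le|z|$ for all $z\in\fP^a$. Then $\limsup_N\|\pi_N(p)\|\le|p|$ for every $p\in\fP^\flat$.
\end{lemma}
\begin{proof}
Let $h\in C(\Sigma)$ be the indicator function of the cell $a$. Take any free ultrafilter on the set of values of $N$. On the ultraproduct Hilbert space, let $\pi'$ be the limit of the $\pi_N$ restricted to $\fP^\flat$, and let $P$ be the limit of $\pi_N(h)$. It suffices to show that $\|\pi'(p)\|\le|p|$.

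For $f\in C(\Omega)$ write $f=\tilde f+hfh$, where $\tilde f=f(1-h)\in\fP^a$. If $f$ is centered, so is $\tilde f$. Expand a core word $w\in\fP^\flat$ in this way. Every term of $hwh$ then begins with a factor $hw'h$, where $w'$ is a core word in $\fP^a$. By hypothesis and Lemma \ref{core}(a), $\|\pi_N(hw'h)\|=O(N^{-1/2})$. Hence $P\pi'(w)P=0$.

Since $P$ commutes with $\pi'(D)$ and $\pi'(C(\Omega))$, Lemma \ref{normal} gives
\[
P\pi'(z)P=\pi'(z_0)P\qquad\text{for all }z\in\fP^\flat .
\]
This operator is positive when $\rho(z)\ge0$. By \eqref{test}, $\|\pi'(p)\|\le|p|$ on the reducing subspace $\mathcal L=[\pi'(\fP^\flat)\ran P]$.

Now write $p$ as a fixed sum of products of elements of $\cA$ and $C(\Omega)$. For such an expression, let a tilde denote the replacement of each $f\in C(\Omega)$ by $\tilde f$. Telescoping gives
\[
\tilde p-p=\sum_tg_th\tilde u_t^*,
\]
where the finitely many products $g_t,u_t$ do not depend on $N$. So for every $\theta>0$ there is a constant $C_\theta$, independent of $N$, such that
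\[
\rho(\tilde p^*\tilde p)\le(1+\theta)|p|^2+C_\theta\sum_t\rho(\tilde u_th\tilde u_t^*).
\]
Only elements of $\fP^a$ occur here. By hypothesis $\pi_N$ factors through the $C^*$-algebra generated by $\rho(\fP^a)$, so the inequality holds for $\pi_N$ and passes to the limit. The subspace $\mathcal L^\perp$ is invariant under $\pi'$ and is annihilated by $P$. On it the tildes have no effect and the last sum vanishes. Thus $\|\pi'(p)\|^2\le(1+\theta)|p|^2$ on $\mathcal L^\perp$. Let $\theta\to0$.
\end{proof}

Apply Lemma \ref{onecell} to a summand in Proposition \ref{birth} on which $\pi(p)$ has the largest norm; if that summand is $\cH_0$, use Proposition \ref{birth}(a) instead. We obtain
\begin{equation}\label{limit}
\limsup_{N\to\infty}\|\pi(p)\|\le|p|\qquad\text{for all }p\in\fP^\flat .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{mainineq} cannot be achieved for any $m,\delta$. The set $\mathcal P_L$ is compact, and evaluation on contractions is uniformly Lipschitz in the coefficients. So there is a finite set $\mathcal F\subseteq\mathcal P_L$ with the following property. For every $n$ there is an $(n,1/n)$-incoherent tuple $T^{(n)}$ on some $H_{I_n}$ for which every partition violates \eqref{mainineq}, with $\epsilon/2$ in place of $\epsilon$, for some $p\in\mathcal F$.

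Let $T$ be the corresponding tuple in $\cM$. The span of $\bigcup_m\cW_m(T)$ is a $*$-algebra stable under $E$, and its closure $\cA$ satisfies \eqref{incoh}. By \eqref{limit}, for large $N$ the partition $Q$ constructed above satisfies
\[
\|p(T,Q)\|\le\lim_\cU\|p(T^{(n)},\widehat Q)\|+\epsilon/4\qquad\text{for all }p\in\mathcal F .
\]
Its representatives give a contradiction for $\cU$-almost all $n$.

To obtain \eqref{mainspec}, let $C$ bound the norms of all $p\in\mathcal P_L$ on contractions. For each $\lambda$ in a finite $\epsilon/4$-net of $[-C,C]$, choose a real polynomial $g_\lambda$ such that, on $[-C,C]$,
\[
g_\lambda(x)\ge\tfrac34\ \text{ if }|x-\lambda|\le\tfrac\epsilon4,\qquad |g_\lambda(x)|\le\tfrac14\ \text{ if }|x-\lambda|\ge\tfrac\epsilon2 .
\]
Apply \eqref{mainineq} with error $\min(\epsilon,1/4)$, and with $L$ enlarged to include all $g_\lambda(p)$. If \eqref{mainspec} failed, then some $g_\lambda(p)$ would have norm at least $3/4$ at $(T,Q)$ and at most $1/4$ at $(T,\widehat Q)$. This is impossible.
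\end{proof}

\begin{remark}\label{needed}
Let $T$ be the cyclic shift on $\ell^2(\Z/n)$ with $n\ge4$, and let $\varepsilon$ be a diagonal matrix of signs. Then
\[
\sum_{j=1}^3(\varepsilon T^j\varepsilon T^{-j})^2=3
\]
for every choice of signs. In the free model with symmetric signs, each diagonal entry of this sum is a sum of three free Haar unitaries, which has norm $2\sqrt2$ by \cite{AO}. So some incoherence is necessary. The shift is a product of two unitaries whose entries all have modulus $n^{-1/2}$. Hence the hypothesis must be placed on words, and not only on the $T_j$.
\end{remark}

\section{Applications}\label{apps}

\subsection{Tight frames}
\begin{proof}[Proof of Theorem \ref{frames}]
As above, it suffices to treat a sequence of frames with coherence tending to zero and finitely many polynomials. Let $P_n$ be the Gram matrix of the $n$-th frame divided by $R$. It is a projection with constant diagonal $1/R$. The analysis operator, divided by $\sqrt R$, identifies the tuple $(S_\omega)$ with $(RP_nQ_\omega P_n)$ on $\ran P_n$. Let $P=(P_n)\in\cM$. Then $\cA=\operatorname{span}\{1,P\}$ satisfies \eqref{incoh} with $D=\C$.

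By Lemmas \ref{core}(b) and \ref{normal}, the faithful expectation $E\otimes\tau$ is scalar on the algebra generated by $P_n$ and $\widehat Q$. It is given there by $\varphi(z)=\mu(z_0)$, which vanishes on alternating products of centered elements. So $\varphi$ is the free product trace, and $|z|$ is the norm in the reduced free product. Put $z=P\,p\bigl((RP1_\omega P)_\omega\bigr)P\in\fP^\flat$. Then $|z|=\|p(Y)\|$, and \eqref{limit} gives the upper bound.

For the lower bound, let $k=P-1/R$. Lemma \ref{normal}(b) gives
\[
E(kQ_\omega k)=\mu(\omega)(R-1)/R^2\ne0,
\]
so no $Q_\omega$ vanishes. Hence $\|\pi(v)\|\ge\|\pi(v_0)\|\ge|\varphi(v)|$ for all $v\in\fP^\flat$. Take $v=(z^*z)^l$ and let $l\to\infty$. Since $\varphi$ is faithful, we get $\|\pi(z)\|\ge|z|$. The statement about spectra follows by using the polynomials $g_\lambda$ in both directions.
\end{proof}

For real numbers $c_\omega$ with distribution $\kappa$ under $\mu$, the operator $\sum_\omega c_\omega Y_\omega$ has distribution $\kappa^{\boxplus R}$, the free convolution power \cite{NS}. So the linear case of Theorem \ref{frames} already answers question (i) for frame multipliers.

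\begin{corollary}\label{mult}
Let $\kappa$ be a finitely supported probability measure on $\mathbb R$, and let $R>1$ and $\epsilon>0$. Every unit norm tight frame with bound $R$ and sufficiently small coherence admits weights $c_i\in\operatorname{supp}\kappa$ such that the spectrum of $\sum_ic_if_i\otimes f_i$ is within Hausdorff distance $\epsilon$ of $\operatorname{supp}\kappa^{\boxplus R}$.
\end{corollary}

For example, take $\kappa=(1-\theta)\delta_0+\theta\delta_1$ with $1/R<\theta<1-1/R$. We get a subframe whose optimal frame bounds are within $\epsilon$ of
\[
\bigl(\sqrt{\theta(R-1)}\pm\sqrt{1-\theta}\bigr)^2 .
\]

One partition can also serve $r$ frames with a common index set, whatever their relative position. Apply Theorem \ref{main} on $\ell^2(I;\C^r)$ to the projections $P^{(j)}\otimes e_{jj}$, where $P^{(j)}$ is the normalized Gram matrix of the $j$-th frame. This gives the upper norm bounds and spectral inclusions of Theorem \ref{frames} for all $r$ frames at once.

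\subsection{Gabor systems}
Let $R\ge2$ be an integer and let $g(x)=e^{iMx^3}1_{[0,1)}(x)$. The system
\[
\{e^{2\pi ibx}g(x-a):(a,b)\in R^{-1}\Z\times\Z\}
\]
is a unit norm tight frame for $L^2(\mathbb R)$ with bound $R$. Distinct elements with the same $a$ are orthogonal. For different $a$, the inner product is an integral over an interval whose phase has second derivative of modulus at least $6M/R$. By van der Corput's lemma the coherence is $O(\sqrt{R/M})$. So Theorem \ref{frames} applies for large $M$, as it does to any tight lattice Gabor frame of small coherence.

This example shows why a selection is needed. An independent random partition of the lattice into at least two parts almost surely has arbitrarily large boxes inside each part. Testing on the frame elements at their centers shows that every $S_\omega$ then has both $0$ and $R$ in its spectrum. No part is a frame, however small the coherence.

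\subsection{Exponential systems}
Let $S\subseteq[0,1)^d$ have measure $1/R$. The functions $\sqrt R\,e^{2\pi in\cdot x}$, $n\in\Z^d$, form a unit norm tight frame for $L^2(S)$ with bound $R$. Its coherence is $R\sup_{n\ne0}|\widehat{1_S}(n)|$. When this number is small, Theorem \ref{frames} partitions $\Z^d$ into sets of frequencies whose frame operators have the joint spectral behavior of the free tuple $Y$. No regularity of $S$ is required.

\subsection{Spectral radius}
The last application is nonlinear and not self-adjoint.

\begin{corollary}
For every $\epsilon>0$ there are $m,\delta$ with the following property. Let $T$ be an $(m,\delta)$-incoherent contraction on $\ell^2(I)$ with zero diagonal, whose rows and columns have norm at most $\sigma\le1$. Then there is a diagonal operator $\varepsilon$ of signs such that $\varepsilon T$ has spectral radius at most $\sigma+\epsilon$.
\end{corollary}
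\begin{proof}
In the free model with symmetric signs, $\widehat\varepsilon$ interchanges $\ran\Pi$ and $\ran\Pi^\perp$. So $\widehat\varepsilon=V+V^*$ with $V=\Pi\widehat\varepsilon$. By \eqref{pingpong},
\[
V^*TV=0,\qquad\|TV\|^2=\|V^*E(T^*T)V\|\le\sigma^2,
\]
and likewise $\|V^*T\|\le\sigma$. Hence
\[
\|(\widehat\varepsilon T)^l\|=\Bigl\|\sum_{j=0}^l(VT)^j(V^*T)^{l-j}\Bigr\|\le(l+1)\sigma^{l-1}.
\]
The $l$-th root of the right side tends to $\sigma$, uniformly for $0\le\sigma\le1$. Fix a large $l$ and apply Theorem \ref{main}, with a sufficiently small error, to the polynomial $(\varepsilon T)^l$.
\end{proof}

The coefficient of $\sigma$ cannot be lowered. A normalized symmetric conference matrix of large order is incoherent, and each of its signings is unitary.

\end{document}
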